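\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title{Descent with cutoffs: Optimal volume distortion of Euclidean sets\\ and Lipschitz bijections onto grids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the measured descent method of Krauthgamer, Lee, Mendel and Naor to glue vector-valued cutoff functions across scales. We prove that every $n$-point subset of Hilbert space has an embedding that is $(k,O(\sqrt{\log n}))$-volume-respecting for all $k$ at once, and we determine the optimal volume distortion for each $k\le\sqrt n$ up to a universal constant. This settles a problem of Dunagan and Vempala and of Krauthgamer, Linial and Magen. The best previous bound valid for all $k$ was Lee's $O(\sqrt{\log n}\log\log n)$.

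We then study bijections onto the grid $\{1,\dots,n\}^d$. For every metric space with $n^d$ points, the sizes of balls determine the least Lipschitz constant of such a bijection up to a polylogarithmic factor. For subsets of $\Z^d$, Feige asked whether this constant is bounded, and Dymond, Kalu\v za and Kopeck\'a showed that it is not. We prove that its worst-case value lies between $(\log n)^{c}$ and $O((\log n)^{3/d})$, where $c=c(d)>0$.
\end{abstract}

\section{Introduction}

Volume-respecting embeddings, introduced by Feige~\cite{Feige}, are a basic tool for placing a metric space in few dimensions with few collisions. If the image of every subset spans a simplex of nearly maximal volume, then a random projection is unlikely to send many points to the same place. For general $n$-point spaces, Krauthgamer, Lee, Mendel and Naor~\cite{KLMN} obtained the optimal volume distortion $O(\log n)$.

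This paper concerns two further questions from this line of work. The first is about sets that are Euclidean to begin with. The identity map is of no use here, since three collinear points span no area. The problem of finding the best volume distortion for such sets was raised in~\cite{DV,KLM}. The second question starts where the random projection ends. The projection yields a subset of $\Z^d$, which may be very spread out. Feige asked how much it costs to pack such a set into a cube with no empty sites (see~\cite{Problems,DKK}).

Our embedding rests on the key idea of~\cite{KLMN}, called \emph{measured descent}: index the coordinates by the mass of a ball instead of its radius. A scale at which the balls around a point grow by a factor $e^g$ then receives about $g$ coordinates, although there are only $O(\log n)$ coordinates in all. We show that in Hilbert space, making a point exactly orthogonal to everything far from it costs a factor $\sqrt g$ in the Lipschitz constant. This is precisely what $g$ coordinates pay for.

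\myparagraph{Applications} For the shortest-path metric of a graph, the Lipschitz constant of a layout is the length of its longest edge. Polylogarithmic approximations for injective layouts in $\Z^d$ go back to Feige~\cite{Feige} for $d=1$ and to Vempala~\cite{Vempala} for $d\ge2$. Our results show that requiring the layout to fill a cube changes the optimum by at most a polylogarithmic factor. They also give an explicit quantity, computable in polynomial time, that estimates this optimum within such a factor.

\subsection{Notation}

Let $(X,d_X)$ be a finite metric space. We write $B(x,r)$ and $\bar B(x,r)$ for open and closed balls, and $[n]=\{1,\dots,n\}$. Logarithms are natural, and $H$ denotes a Hilbert space. The \emph{local growth} at $x$ and scale $r$ is
\[
V(x,r)=\log\frac{|B(x,8r)|}{|B(x,r/8)|}.
\]

\myparagraph{Volume-respecting embeddings} For a $k$-point set $S\subseteq X$, let $\vol(S)$ be the supremum of $\vol_{k-1}(\conv f(S))$ over all $1$-Lipschitz maps $f:S\to\ell_2$. A $1$-Lipschitz map $F:X\to H$ is \emph{$(k,\eta)$-volume-respecting} if $\vol(S)\le\eta^{k-1}\vol_{k-1}(\conv F(S))$ for every such $S$. We work with a stronger property, also used in~\cite{KLMN,Lee09}.

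\begin{definition}[Rigid embedding]
A $1$-Lipschitz map $F:X\to H$ is $D$-rigid if
\[
\dist\bigl(F(x),\spn F(Y)\bigr)\ge d_X(x,Y)/D\qquad\text{for all $x\in X$ and all nonempty $Y\subseteq X$.}
\]
\end{definition}

\myparagraph{Bijections onto grids} When $|X|=n^d$, let $\beta_d(X)$ be the least Lipschitz constant of a bijection $X\to[n]^d$, where the grid carries the Euclidean metric. Put
\[
C_d(n)=\max\{\beta_d(S):S\subset\Z^d,\ |S|=n^d\},\qquad
\Delta_d(X)=\max_{x\in X,\ r>0}\frac{(|\bar B(x,r)|-1)^{1/d}}{r}.
\]
In all statements about grids, $d$ is fixed and constants may depend on it.

\subsection{Results}

The first theorem determines the worst-case volume distortion of Euclidean sets.

\begin{theorem}[Euclidean volume distortion]\label{thm:volume}
Every subset of Hilbert space with $n\ge3$ points has an $O(\sqrt{\log n})$-rigid embedding that is $(k,\eta_k)$-volume-respecting for all $2\le k\le n$, where
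\[
\eta_k=O\Bigl((\log n)^{\frac12-\frac1{2(k-1)}}\Bigr).
\]
For each $k\le\sqrt n$ this is optimal up to a universal constant, even for $n$ equally spaced points on a line.
\end{theorem}

The upper bound is proved in Sections~\ref{sec:lemmas} and~\ref{sec:descent}. Rao~\cite{Rao} obtained $O(\sqrt{\log n\log k})$ for sets of polynomial aspect ratio. Lee~\cite{Lee09} removed that assumption and proved the bounds $O(\sqrt{\log n}\,(\log k)^{1/4})$ and $O(\sqrt{\log n}\log\log n)$. The line is the known obstruction~\cite{DV,KLM}, and we include a short proof of the lower bound to have it for each $k$. Chang, Naor and Ren~\cite{CNR} used local growth estimates to remove a similar $\log\log n$ factor from the Euclidean distortion of subsets of $\ell_1$. Their estimates concern pairs of points, and we do not use them.

\myparagraph{Bijections onto grids} Dymond, Kalu\v za and Kopeck\'a~\cite{DKK} proved that $C_d(n)$ is unbounded for $d\ge2$, leaving its rate of growth open. Dymond~\cite{Dymond} obtained an upper bound of order $\log n$ for random sets. For the worst case we know of no earlier upper bound below a power of $n$, and of no explicit lower bound.

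\begin{theorem}[Lattice sets]\label{thm:lattice}
For every $d\ge2$ there are $c,C>0$ such that for all large $n$,
\[
(\log n)^{c}\le C_d(n)\le C(\log n)^{3/d}.
\]
\end{theorem}

Thus $C_d(n)=(\log n)^{\Theta(1)}$. We do not determine the exponent. The two bounds are proved in Sections~\ref{sec:fold} and~\ref{sec:lower}, by arguments independent of Theorem~\ref{thm:volume}. Combining the upper bound with rigid embeddings gives a result for all metric spaces.

\begin{theorem}[General metrics]\label{thm:general}
Let $d\ge2$ and $n\ge2$. Every metric space $X$ with $n^d$ points satisfies
\[
\tfrac13\Delta_d(X)\le\beta_d(X)\le O\bigl((\log n)^{\frac32+\frac5d}\bigr)\Delta_d(X).
\]
If $X$ is a subset of Hilbert space, the exponent improves to $1+\frac5d$.
\end{theorem}

\subsection{The main technical lemmas}\label{sec:lemmas}

The objects that we glue are the following.

\begin{definition}[Cutoff]
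Let $r>0$ and $g\ge1$. An $(r,g)$-cutoff is a map $\phi:X\to H$ such that
\begin{enumerate}
\setlength{\itemsep}{0in}
\item $\|\phi(x)\|\le1$ for all $x$, and $\|\phi(x)\|\ge\frac12$ whenever $V(x,r)\le g$;
\item $\langle\phi(x),\phi(y)\rangle=0$ whenever $d_X(x,y)\ge2r$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cutoff}
For all $r>0$ and $g\ge1$, every finite metric space has an $(r,g)$-cutoff with Lipschitz constant $O(g/r)$. Every finite subset of Hilbert space has one with Lipschitz constant $O(\sqrt g/r)$.
\end{lemma}

\begin{lemma}[Main embedding lemma]\label{lem:main}
Let $|X|=n\ge3$ and $\alpha\ge1$. Suppose that for all $r>0$ and $1\le g\le4\log n$ there is an $(r,g)$-cutoff on $X$ with Lipschitz constant at most $\sqrt{\alpha g}/r$. Then $X$ has an $O(\sqrt{\alpha\log n})$-rigid embedding.
\end{lemma}

We may take $\alpha=O(1)$ in Hilbert space. In general we may take $\alpha=O(\log n)$, which recovers the $O(\log n)$-rigid embeddings of~\cite{KLMN}.

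\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:volume}]
The two lemmas give a $D$-rigid map $F_0$ with $D=O(\sqrt{\log n})$. The map $F=(\mathrm{id}\oplus F_0)/\sqrt2$ is $\sqrt2D$-rigid and contracts distances by a factor of at most $\sqrt2$.

Let $S=\{x_1,\dots,x_k\}$ and $\delta_i=d_X(x_i,\{x_1,\dots,x_{i-1}\})$. For any map $f$ into Hilbert space,
\begin{equation}\label{eq:heights}
(k-1)!\,\vol_{k-1}(\conv f(S))=\prod_{i=2}^k h_i,
\end{equation}
where $h_i$ is the distance from $f(x_i)$ to the affine hull of $f(x_1),\dots,f(x_{i-1})$. If $f$ is $1$-Lipschitz, then $h_i\le\delta_i$. For $f=F$ we have $h_2\ge\delta_2/\sqrt2$, and $h_i\ge\delta_i/(\sqrt2D)$ for $i\ge3$. Hence $\eta_k\le\sqrt2\,D^{(k-2)/(k-1)}$.
\end{proof}

\section{Descent with cutoffs}\label{sec:descent}

Throughout this section, $\chi:[0,\infty)\to[0,1]$ equals $1$ on $[0,\frac12]$, vanishes on $[1,\infty)$, and is linear in between. We first construct the cutoffs. The Euclidean construction is in the spirit of Lee's local random projections~\cite{Lee09}.

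\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
For general $X$ we use the decomposition of~\cite{CKR,FRT}, as stated in~\cite[Section~1.3]{KLMN}. For $r>0$ there is a random partition $P$ of $X$ into sets of diameter at most $r$ such that, for each $x$, with probability at least $\frac12$ the part $P(x)$ containing $x$ contains the ball
\[
B\Bigl(x,\ r\Big/\Bigl(16+16\log\tfrac{|B(x,r)|}{|B(x,r/8)|}\Bigr)\Bigr).
\]
Let $(e_C)_{C\subseteq X}$ be orthonormal vectors. The random vector
\[
\phi(x)=\min\{1,\,32g\,d_X(x,X\setminus P(x))/r\}\,e_{P(x)},
\]
viewed as an element of $L_2(\ell_2)$, defines a $(64g/r)$-Lipschitz $(r,g)$-cutoff.

Now let $X\subset\R^m$. Let $N$ be a maximal subset of $\{x\in X:V(x,r)\le g\}$ whose distances are all at least $r/4$. Then
\begin{equation}\label{eq:net}
|N\cap B(x,3r)|\le e^g\qquad\text{for all }x\in X.
\end{equation}
Indeed, choose $z^*\in N\cap B(x,3r)$ minimizing $|B(z^*,r/8)|$. The balls $B(z,r/8)$ with $z\in N\cap B(x,3r)$ are disjoint and lie in $B(z^*,8r)$, which has at most $e^g|B(z^*,r/8)|$ points.

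For $z\in N$ define the local Voronoi cell
\[
A_z=\{w\in\R^m:\ |w-z|<|w-z'|\text{ for all }z'\in N\setminus\{z\}\text{ with }|z-z'|<2r\}.
\]
Let $\sigma=r/(100\sqrt g)$, and let $p_x$ be the density of $x+\sigma G$, where $G$ is a standard Gaussian vector. Set
\[
\phi(x)=\Bigl(\chi(|x-z|/r)\,\mathbf 1_{A_z}\sqrt{p_x}\Bigr)_{z\in N}\in\ell_2(N;L_2(\R^m)).
\]
Only the indices $z\in B(x,r)$ contribute, which gives the orthogonality condition. The cells with these indices are disjoint, so $\|\phi(x)\|\le1$. For the same reason, changing the factors $\sqrt{p_x}$ and $\chi$ one at a time gives
\[
\|\phi(x)-\phi(y)\|\le\|\sqrt{p_x}-\sqrt{p_y}\|_2+\frac{2\sqrt2}{r}|x-y|\le\Bigl(\frac1{2\sigma}+\frac{2\sqrt2}{r}\Bigr)|x-y|.
\]
Here we used $\langle\sqrt{p_x},\sqrt{p_y}\rangle=e^{-|x-y|^2/8\sigma^2}$.

Finally suppose that $V(x,r)\le g$. Choose $z_0\in N$ with $|x-z_0|<r/4$, and put $w=x+\sigma G$. If $z\in N$ satisfies $r/2\le|x-z|<3r$ and $|w-z|\le|w-z_0|$, then
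\[
2\sigma\langle G,z-z_0\rangle\ge|x-z|^2-|x-z_0|^2\ge3r^2/16.
\]
Since $|z-z_0|\le4r$, this has probability at most $e^{-2.6g}$. By~\eqref{eq:net}, with probability at least $\frac34$ the point $z$ of $N\cap B(x,3r)$ nearest to $w$ is unique and lies in $B(x,r/2)$. In that case $w\in A_z$ and $\chi(|x-z|/r)=1$. Therefore $\|\phi(x)\|^2\ge\frac34$.
\end{proof}

\subsection{Proof of main embedding lemma}

We construct two maps $\Phi$ and $\Psi$, each $O(\sqrt{\alpha\log n})$-Lipschitz, with the following property. For every $x$ and every $r=2^j\le\diam X$, one of the two maps, call it $F$, admits a vector $u$ with
\begin{equation}\label{eq:test}
\|u\|\le2,\qquad\langle u,F(x)\rangle=\Omega(r),\qquad\langle u,F(y)\rangle=0\ \text{ whenever }d_X(x,y)\ge2r.
\end{equation}
Given $x\notin Y$, choose $r=2^j$ with $2r\le d_X(x,Y)<4r$. Then~\eqref{eq:test} shows that $F(x)$ is at distance $\Omega(d_X(x,Y))$ from $\spn F(Y)$. So a rescaling of $\Phi\oplus\Psi$ proves the lemma.

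\myparagraph{Scales with large growth} For $t=1,\dots,\lfloor\log n\rfloor$ let
\[
R_t(x)=\min\{R:|\bar B(x,R)|\ge e^t\}.
\]
These functions are positive and $1$-Lipschitz. They are the scale functions of measured descent, which we use through smooth weights as in~\cite{Lee05}. Fix a Lipschitz function $\theta:\R\to[0,1]$ that equals $1$ on $[\frac18,8]$ and vanishes outside $(\frac1{16},16)$. Put
\[
b_j(x)=\Bigl(\sum_t\theta\bigl(R_t(x)/2^j\bigr)^2\Bigr)^{1/2}\qquad(j\in\Z).
\]

\begin{claim}\label{claim:weights}
For all $x,y\in X$ we have $b_j(x)^2\ge\lfloor V(x,2^j)\rfloor$, and
\[
\sum_jb_j(x)^2\le8\log n,\qquad\sum_j4^j|b_j(x)-b_j(y)|^2=O(\log n)\,d_X(x,y)^2.
\]
\end{claim}

\begin{proof}
Let $r=2^j$. At least $\lfloor V(x,r)\rfloor$ integers $t$ satisfy $|B(x,r/8)|<e^t\le|B(x,8r)|$, and each of them has $R_t(x)\in[r/8,8r]$. This gives the first assertion.

For fixed $t$ and $x$, the value $\theta(R_t(x)/2^j)$ is nonzero for at most eight values of $j$. Moreover, $x\mapsto2^j\theta(R_t(x)/2^j)$ is $O(1)$-Lipschitz. Summing over $t$, and using the triangle inequality in $\ell_2$, gives the other two assertions.
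\end{proof}

For integers $l\ge0$ with $4^l\le\log n$, let $\phi_{j,l}$ be the given $(2^j,4^{l+1})$-cutoff. Let $w_l(b)=\min\{2^l,(2b-2^l)_+\}$. This function is $2$-Lipschitz, equals $2^l$ for $b\ge2^l$, and vanishes for $b\le2^{l-1}$. In particular $\sum_lw_l(b)^2=O(b^2)$. Define
\[
\Phi=\bigoplus_{j,l}\Phi_{j,l},\qquad\Phi_{j,l}(x)=2^{j-l}\,w_l(b_j(x))\,\phi_{j,l}(x).
\]
Then
\[
\|\Phi_{j,l}(x)-\Phi_{j,l}(y)\|\le2^{j-l+1}|b_j(x)-b_j(y)|+2\sqrt\alpha\,w_l(b_j(y))\,d_X(x,y).
\]
Square this, sum over $l$, and then sum over $j$. Claim~\ref{claim:weights} shows that $\Phi$ is $O(\sqrt{\alpha\log n})$-Lipschitz.

Suppose that $r=2^j$ and $V(x,r)\ge1$. Choose $l$ with $4^l\le V(x,r)<4^{l+1}$. Then $b_j(x)\ge2^l$, so $\|\Phi_{j,l}(x)\|\ge r/2$. The unit vector in the direction of $\Phi_{j,l}(x)$ satisfies~\eqref{eq:test}.

\myparagraph{Scales with small growth} Here we use random samples, as in Bourgain's embedding~\cite{Bourgain}. Write $\chi_i(s)=\chi(s/2^i)$. For $W\subseteq X$ and $z\in W$, let $i_z$ be the largest integer with
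\[
2^{i_z}\le\min\{\diam X,\ \tfrac12d_X(z,W\setminus\{z\})\}.
\]
Let $\Psi_W$ be the map whose coordinates, for each $z\in W$, are
\[
2^{i_z}\chi_{i_z}(d_X(\cdot,z))\qquad\text{and}\qquad2^i(\chi_i-\chi_{i-1})(d_X(\cdot,z)),\quad i\le i_z.
\]
Each coordinate is $4$-Lipschitz. The balls $B(z,2^{i_z})$ are disjoint, so at most three coordinates are nonzero at any point. Hence $\Psi_W$ is $O(1)$-Lipschitz. For $j\le i_z$, the identity
\[
2^j\chi_j=2^{j-i_z}\cdot2^{i_z}\chi_{i_z}-\sum_{j<i\le i_z}2^{j-i}\cdot2^i(\chi_i-\chi_{i-1})
\]
gives a vector $u_{z,j}$ of norm at most $2$ with $\langle u_{z,j},\Psi_W(y)\rangle=2^j\chi_j(d_X(y,z))$ for all $y$.

For $t=1,\dots,\lceil\log2n\rceil$, let $W_t$ contain each point independently with probability $e^{-t}$. View $\Psi_{W_t}$ as a map into $L_2(\ell_2)$, and set $\Psi=\bigoplus_t\Psi_{W_t}$. This map is $O(\sqrt{\log n})$-Lipschitz.

Suppose that $r=2^j\le\diam X$ and $V(x,r)<1$. Let $M=|B(x,8r)|$ and $t=\lceil\log2M\rceil$. Let $\mathcal E$ be the event that $W_t\cap B(x,8r)$ is a single point $z$ and that $z\in B(x,r/8)$. Then
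\[
\Pr[\mathcal E]\ge\frac Me\cdot e^{-t}(1-e^{-t})^{M-1}\ge\frac1{4e^2}.
\]
On $\mathcal E$ we have $j\le i_z$ and $\chi_j(d_X(x,z))=1$, while $\chi_j(d_X(y,z))=0$ whenever $d_X(x,y)\ge2r$. So the random vector $u=\mathbf 1_{\mathcal E}\,u_{z,j}$ in the $t$-th summand satisfies~\eqref{eq:test}. This proves Lemma~\ref{lem:main}. \qed

\subsection{Optimality}

We prove the last assertion of Theorem~\ref{thm:volume}. It is trivial for $k=2$, so let $3\le k\le\sqrt n$. Let $F:\{0,\dots,n-1\}\to H$ be $1$-Lipschitz, and extend it by reflections to a $1$-Lipschitz map on $\Z$ with period $2n-2$. Averaging $x$ over a period, put
\[
E_j=4^{-j}\,\E_x\|F(x+2^j)-F(x)\|^2\in[0,1].
\]
For $r=2^j$, the parallelogram identity gives
\[
\E_x\|F(x+r)-2F(x)+F(x-r)\|^2=4r^2(E_j-E_{j+1}).
\]
The differences $E_j-E_{j+1}$ telescope, so this quantity is $O(r^2/\log n)$ for some $r\le\sqrt n/2$.

For $0\le x<n/2$, the progression $S=\{x,x+r,\dots,x+(k-1)r\}$ lies in the domain of $F$. For some such $x$, the $k-2$ second differences of $F$ along $S$ have mean square $O(r^2/\log n)$. They bound the heights $h_3,\dots,h_k$ in~\eqref{eq:heights}, so the inequality of arithmetic and geometric means gives
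\[
(k-1)!\,\vol_{k-1}(\conv F(S))\le r\cdot\bigl(O(r/\sqrt{\log n})\bigr)^{k-2}.
\]
On the other hand, the $1$-Lipschitz map $x+ir\mapsto r(e_1+\dots+e_i)$ shows that $(k-1)!\vol(S)\ge r^{k-1}$. The lower bound follows. \qed

\section{Lipschitz bijections onto grids}

We first treat subsets of $\Z^d$, and then reduce the general case to this one.

\subsection{Folding a lattice set}\label{sec:fold}

Let $S\subset\Z^d$ have $n^d$ points, with $n$ large. Put $\T=(\R/n\Z)^d$, $\e=1/\log n$ and $L=C_0(\log n)^{3/d}$, where $C_0$ is a large constant. Partition $\T$ into congruent cubes of side $s\in[L,2L]$.

We will need two lemmas. The first wraps $S$ around $\T$ almost evenly. The second removes the remaining error.

\begin{lemma}\label{lem:wrap}
There is an $O(L)$-Lipschitz map $f:S\to\T$ such that every cube $Q$ of the partition satisfies $\bigl||f^{-1}(Q)|-s^d\bigr|\le\e s^d$.
\end{lemma}

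\begin{proof}
Let $\ell=n/L$. For $v\in\Z^d$ put $D_v=\ell(v+[0,1)^d)$ and $\zeta_v(x)=(1-\dist(x,D_v)/\ell)_+$. Let the vectors $\xi_v$ be independent and uniform in $[0,n)^d$. At most $3^d$ of the functions $\zeta_v$ are nonzero at any point, so $\sum_v\zeta_v\xi_v$ is always $AL$-Lipschitz, where $A=2\cdot3^d\sqrt d$. Hence the map
\[
h(x)=2ALx+\sum_v\zeta_v(x)\xi_v
\]
satisfies $AL|x-y|\le|h(x)-h(y)|\le3AL|x-y|$. Let $f$ be $h$ reduced modulo $n\Z^d$. If $x\in D_v$, then $\zeta_v(x)=1$, so $f(x)$ is uniform on $\T$. Thus $\E|f^{-1}(Q)|=s^d$.

Let $N_v$ be the number of $x\in S\cap D_v$ with $f(x)\in Q$. The set $h(D_v)$ has diameter $O(n)$, so it meets $O(1)$ lifts of $Q$ to $\R^d$. Each lift contains $O(1)$ points of the $L$-separated set $h(S)$. Hence $N_v=O(1)$.

The variable $N_v$ depends only on the $\xi_{v'}$ with $\|v-v'\|_\infty\le1$. So the $N_v$ with $v$ in a fixed residue class modulo $3$ are independent. Bernstein's inequality, applied to each class, bounds the probability of failure for $Q$ by $O(\exp(-\Omega(\e^2L^d)))$. There are at most $n^d$ cubes, and $\e^2L^d=C_0^d\log n$, so a union bound finishes the proof.
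\end{proof}

The next lemma uses Moser's flow~\cite{Moser} along the heat semigroup, as in Kim and Milman~\cite{KM}. Rivi\`ere and Ye~\cite{RY} gave a dyadic construction for the same purpose, which is used in~\cite{Dymond}.

\begin{lemma}\label{lem:flow}
Let $\rho$ be a smooth function on $\T$ with mean $1$. Suppose that $|\rho-1|\le\e$ and that the first and second derivatives of $\rho$ are $O(\e)$. Then some $O(1)$-Lipschitz map $T:\T\to\T$ pushes $\rho\,dx$ forward to Lebesgue measure.
\end{lemma}

\begin{proof}
Let $\rho_t=e^{t\Delta}\rho$ and $v_t=-\nabla\log\rho_t$. Then $\partial_t\rho_t+\mathrm{div}(\rho_tv_t)=0$, so the flow $T_t$ of the field $v_t$ pushes $\rho\,dx$ to $\rho_t\,dx$. We have $|\rho_t-1|\le\e\le\frac12$. The standard estimates for the heat semigroup on $\T$ give
\[
\|\nabla^i(\rho_t-1)\|_\infty=O(\e)\,(1+t)^{-i/2}e^{-\Omega(t/n^2)}\qquad(i=0,1,2).
\]
Therefore $\int_0^\infty\|v_t\|_\infty\,dt<\infty$ and $\int_0^\infty\|\nabla v_t\|_\infty\,dt=O(\e\log n)=O(1)$. The first bound shows that $T_t$ converges uniformly to a map $T$. By Gr\"onwall's inequality, the second shows that all $T_t$, and hence $T$, are $O(1)$-Lipschitz. Since $\rho_t\to1$, the map $T$ has the required pushforward.
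\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:lattice}]
Take $f$ from Lemma~\ref{lem:wrap}. For $x\in S$, let $\rho^x$ be the uniform probability density on the cube containing $f(x)$, convolved with a fixed smooth probability density supported in the unit ball. Then $\rho=\sum_x\rho^x$ satisfies the hypotheses of Lemma~\ref{lem:flow}. Let $T$ be the resulting map.

The folding map $\omega(y)=(2\dist(y_i,n\Z))_{i\le d}$ from $\T$ onto $[0,n]^d$ is $2$-Lipschitz and preserves Lebesgue measure. Let $\lambda_x$ be the image of $\rho^x\,dy$ under $\omega\circ T$. This probability measure is supported within distance $O(L)$ of $\omega(T(f(x)))$, and $\sum_x\lambda_x$ is Lebesgue measure on $[0,n]^d$. So the matrix
\[
\bigl(\lambda_x(z-[0,1)^d)\bigr)_{x\in S,\ z\in[n]^d}
\]
is doubly stochastic. By Hall's theorem its support contains a bijection $\pi:S\to[n]^d$. This bijection is within distance $O(L)$ of the $O(L)$-Lipschitz map $\omega\circ T\circ f$. Distinct points of $S$ are at distance at least $1$, so $\pi$ is $O(L)$-Lipschitz.
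\end{proof}

\subsection{General metrics}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $X$ has an $L$-Lipschitz injection into $\Z^d$. If $|\bar B(x,r)|\ge2$, then $Lr\ge1$ and $|\bar B(x,r)|\le(2Lr+1)^d\le(3Lr)^d$. This gives the lower bound.

For the upper bound we follow the random projection argument of~\cite{Feige,Vempala}. Scale the metric so that $\Delta_d(X)=1$. The $j$-th nearest neighbor of any point is then at distance at least $j^{1/d}$, so
\[
\sum_{y\ne x}d_X(x,y)^{-d}\le\Lambda:=1+\log|X|\qquad\text{for all }x.
\]
Let $F$ be a $D$-rigid embedding, which we may take to be finite-dimensional. Let $G:X\to\R^d$ be $DF$ followed by a matrix with independent standard Gaussian entries. With probability at least $\frac23$, the map $G$ is $O(D\sqrt{\log n})$-Lipschitz.

Fix $x_0$, and let $M$ count the points $y\ne x_0$ with $\|G(y)-G(x_0)\|_\infty\le1$. Consider distinct points $x_0,\dots,x_p$ and put $\delta_i=d_X(x_i,\{x_0,\dots,x_{i-1}\})$. Given $G(x_0),\dots,G(x_{i-1})$, rigidity shows that the coordinates of $G(x_i)$ are independent Gaussians of variance at least $\delta_i^2$. Hence $x_1,\dots,x_p$ are all counted with probability at most $\prod_i\delta_i^{-d}$.

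The sum of $\delta_i^{-d}$ over the choices of $x_i$ is at most $i\Lambda$. Therefore $\E\binom Mp\le\Lambda^p$, and $\Pr[M\ge e\Lambda p]\le e^{-p}$. Take $p=\lceil\log(3|X|)\rceil$ and a union bound over $x_0$. We obtain an $O(D\sqrt{\log n})$-Lipschitz map $G$ that sends at most $b^d$ points to each unit cube, for an integer $b=O((\log n)^{2/d})$.

Each cube $b(z+[0,1)^d)$ with $z\in\Z^d$ contains $b^d$ lattice points. So moving the values of $bG$ by $O(b)$ gives an injection $X\to\Z^d$. Since distances in $X$ are at least $1$, this injection is $O(bD\sqrt{\log n})$-Lipschitz. Compose it with the bijection from Section~\ref{sec:fold}. Lemmas~\ref{lem:cutoff} and~\ref{lem:main} allow $D=O(\log n)$ in general and $D=O(\sqrt{\log n})$ in Hilbert space, which gives the stated exponents.
\end{proof}

\section{A lattice set that is hard to fold}\label{sec:lower}

In this section we prove the lower bound in Theorem~\ref{thm:lattice}. The plan follows~\cite{DKK}. We split the map into sheets using topological degree, and apply the maximal stretch argument of Burago and Kleiner~\cite{BK} (see also~\cite{McMullen}) to all sheets at once. We make both steps quantitative. We also replace the porosity argument of~\cite{DKK} by an explicit density, whose irregularities are too sparse for different sheets to cancel each other.

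\myparagraph{The set} Let $n$ be large, and put
\[
q=\lceil\log n\rceil^2,\qquad K=\bigl\lfloor(\log n)^{1/(3d+18)}\bigr\rfloor,\qquad\ell_i=2q^{2i}.
\]
Let $I$ be the largest index with $\ell_I\le n$. The \emph{tubes} of generation $i$ are the sets
\[
\R\times\bigl(q\ell_iz+[0,\ell_i)^{d-1}\bigr),\qquad z\in\Z^{d-1}.
\]
The \emph{blocks} of generation $i$ are the cubes of side $\ell_i$ in these tubes on which the first coordinate lies in $K\ell_i\Z+[0,\ell_i)$.

Start with $\rho_{I+1}\equiv2^{-d}$. For $i=I,\dots,0$, let $\rho_i$ equal $1$ on the blocks of generation $i$, equal $2^{-d}$ on the rest of the tubes of generation $i$, and equal $\rho_{i+1}$ elsewhere. Put $\rho=\rho_0$. The function $\rho_i$ is constant on each cube of the grid $\ell_i\Z^d$. Since $d\ge2$, each later generation occupies at most a fraction $1/q$ of such a cube. Hence
\begin{equation}\label{eq:later}
\text{$\rho=\rho_i$ on all but a fraction $I/q\le1/K$ of each cube of the grid $\ell_i\Z^d$.}
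\end{equation}

Let $P$ consist of $(2\Z)^d$ and all points of $\Z^d$ at which $\rho=1$. Let $N\le2n$ be the largest even integer with $|P\cap[0,N)^d|\le n^d$. Let $S$ be $P\cap[0,N)^d$ together with enough further points of $P\cap[0,N+2)^d$ to make $|S|=n^d$. Write $\Omega=(0,N)^d$.

Put $L=K^c$, and suppose that $f:S\to[n]^d$ is an $L$-Lipschitz bijection. We will reach a contradiction if $c=c(d)>0$ is small. We write $a\lesssim b$ for $a\le L^Cb$, where $C$ depends only on $d$. We choose $c$ so that each of the finitely many factors $L^C$ below is at most $\sqrt K$.

\myparagraph{Volume estimates} Extend $f$ to an $L$-Lipschitz map $\R^d\to\R^d$ by Kirszbraun's theorem. From now on, preimages are taken inside $\Omega$. For $1\le r\le n$, the $4r$-neighborhood of $f(\partial\Omega)$ has volume $O(L^dn^{d-1}r)$. So there is a ball $B_0$ of radius $r_0\gtrsim n$ whose fourfold enlargement lies in $[1,n]^d$ and misses $f(\partial\Omega)$.

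Let $t\ge1$. Every point of $\Omega$ is within distance $O(1)$ of $S$, and $f$ is injective on $S$. Therefore
\begin{equation}\label{eq:regular}
\vol f^{-1}(B(y,t))\lesssim t^d.
\end{equation}
Suppose also that $B(y,t)\subseteq B_0$. The $(t/L)$-neighborhood of a connected component $V$ of $f^{-1}(B(y,t))$ lies in $f^{-1}(B(y,2t))$, and has volume $\gtrsim t^{d-1}\diam V$. So~\eqref{eq:regular} gives
\begin{equation}\label{eq:component}
\diam V\lesssim t.
\end{equation}
Finally, the tent function $\varphi=(1-|\cdot-y|/t)_+$ satisfies
\begin{equation}\label{eq:mass}
\Bigl|\int_\Omega\varphi(f(x))\rho(x)\,dx-\int\varphi\Bigr|\lesssim t^{d-1}.
\end{equation}
To see this, start from $\sum_{x\in S}\varphi(f(x))=\sum_{z\in[n]^d}\varphi(z)$. The points of $S$ outside $[0,N)^d$ contribute nothing. Spreading each other point of $S$ over a cube of side $1$ or $2$ produces the density $\rho$, and spreading each $z$ over a unit cube produces Lebesgue measure. This changes $\lesssim t^d$ terms, each by $\lesssim1/t$.

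\subsection{Sheets}

A \emph{sheet} over a ball $B\subseteq B_0$ is an open set $U\subseteq\Omega$ such that $f(\partial U)$ misses $B$ and the Brouwer degree of $f|_U$ over $B$ is nonzero. In that case $B\subseteq f(U)$, and $U$ is also a sheet over every ball inside $B$. A connected set that meets $U$ and is mapped into $B$ lies in $U$. In particular, if $B$ has radius $t\ge1$, then $U\cap f^{-1}(B)$ contains a ball of radius $t/L$. By~\eqref{eq:regular}, any family of disjoint sheets over $B$ has size $\lesssim1$.

We use the quantitative affine approximation theorem of Li and Naor~\cite{LiNaor} (see also~\cite{HLN}) in the following form. There is $C=C(d)$ such that, for $0<\e<\frac12$ and every $L$-Lipschitz map $f$ from a ball of radius $\sigma$ in $\R^d$ to $\R^d$, there are a sub-ball of radius $\sigma'\ge\sigma\exp(-\e^{-C})$ and an affine map $A$ with $|f-A|\le\e L\sigma'$ on that sub-ball.

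Put $\tau=\exp(-\sqrt{\log n})$.

\begin{claim}\label{claim:new}
Every ball of radius $\sigma\ge n^{1/3}$ in $f^{-1}(B_0)$ contains a sheet over a ball of radius $\sigma\sqrt\tau$.
\end{claim}

\begin{proof}
Apply the theorem with $\e=c_0L^{-d}$, where $c_0>0$ is a small constant depending on $d$. Let $U=B(x',\sigma')$ be the resulting ball. The linear part of $A$ has norm at most $2L$. Let $\varsigma$ be its least singular value.

The ball $U$ contains $\Omega(\sigma'^d)$ points of $S$. They are mapped to distinct lattice points within distance $\e L\sigma'$ of $A(U)$, so
\[
\sigma'^d=O\bigl((L\sigma')^{d-1}((\varsigma+\e L)\sigma'+1)\bigr).
\]
As $\sigma'\ge n^{1/4}$, this forces $\varsigma\ge3\e L$ when $c_0$ is small. The linear homotopy from $f$ to $A$ then avoids $B(A(x'),\e L\sigma')$ on $\partial U$. So $U$ is a sheet over this ball, whose radius is at least $\sigma\sqrt\tau$.
\end{proof}

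The number of sheets is bounded and does not decrease as we zoom in. We therefore descend until it stops growing.

\begin{lemma}\label{lem:sheets}
There are a ball $B=B(y^*,r)\subseteq B_0$ and disjoint sheets $U_1,\dots,U_k$ over $B$, with $1\le k\lesssim1$, such that $\delta:=2\tau r\ge\sqrt n$, the sheets cover $f^{-1}(B)$, and
\begin{equation}\label{eq:colip}
|x-x'|\lesssim|f(x)-f(x')|+\delta\qquad\text{for all $j$ and all }x,x'\in U_j\cap f^{-1}(B).
\end{equation}
\end{lemma}

\begin{proof}
Let $r_m=r_0\tau^{2m}$. Let $k\ge0$ be the least integer such that no ball of radius $r_{k+1}$ in $B_0$ has $k+1$ disjoint sheets. The bound on the number of sheets gives $k\lesssim1$, and hence $r_{k+1}\ge\sqrt n$. By minimality, some ball $B(y^*,r_k)\subseteq B_0$ has disjoint sheets $U_1,\dots,U_k$. Take $r=r_k/2$, so that $\delta=\tau r_k$.

Fix $y\in B$. By additivity of the degree, each $U_j$ contains a component $V_j$ of $f^{-1}(B(y,\delta))$ that is a sheet over $B(y,\delta)$. We claim that
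\[
f^{-1}(B(y,\delta/2))\subseteq V_1\cup\dots\cup V_k.
\]
If a point $x$ violates this, then $B(x,\delta/2L)$ lies in another component of $f^{-1}(B(y,\delta))$. By Claim~\ref{claim:new} it contains a sheet over a ball of radius $r_{k+1}$ inside $B(y,\delta)$. Together with $V_1,\dots,V_k$, this contradicts the choice of $k$.

Thus the $U_j$ cover $f^{-1}(B)$. This set is nonempty, so $k\ge1$. By~\eqref{eq:component}, each set $U_j\cap f^{-1}(B(y,\delta/2))$ has diameter $\lesssim\delta$. Every point of $B$ has a preimage in $U_j$, so chaining along the segment from $f(x)$ to $f(x')$ gives~\eqref{eq:colip}.
\end{proof}

\subsection{A place where all sheets are nearly periodic}

For $y\in B$, choose $g_j(y)\in U_j$ with $f(g_j(y))=y$. The ball $D=B(g_1(y^*),r/4L)$ lies in $U_1$ and is mapped into $B(y^*,r/4)$. By~\eqref{eq:colip}, the map $h=(f,g_1\circ f,\dots,g_k\circ f)$ satisfies
\begin{equation}\label{eq:h}
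|h(x)-h(x')|\lesssim|x-x'|+\delta\qquad(x,x'\in D).
\end{equation}
Let $e$ be the first coordinate vector of $\R^d$.

\begin{lemma}\label{lem:periodic}
There are a generation $i$ with $q\delta\le\ell:=\ell_i\le r/q$, the center $x_0$ of a block of generation $i$, and a vector $v=(v_0,\dots,v_k)$ with $|v|\lesssim1$, such that the following holds. For all $x\in B(x_0,\ell/2)$ and all integers $0\le s\le K^2$, we have $x+s\ell e\in D$ and
\begin{equation}\label{eq:periodic}
|h(x+s\ell e)-h(x)-s\ell v|\lesssim\ell/K.
\end{equation}
\end{lemma}

\begin{proof}
More than $(\log n)^{1/3}+1$ generations satisfy $q\delta\le\ell_i\le r/q$. For these, define balls $D_i$ concentric with $D$. The largest index $i$ gets radius $\ell_i$, and the radius of each other $D_i$ exceeds that of $D_{i+1}$ by $\ell_{i+1}$. All of these balls lie in $D$. Put
\[
\lambda_i=\sup\bigl\{|h(x+\ell_ie)-h(x)|/\ell_i:\ x,\,x+\ell_ie\in D_i\bigr\}.
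\]
Subdividing segments shows that $\lambda_{i+1}\le\lambda_i$, and~\eqref{eq:h} gives $\lambda_i\lesssim1$. So for some $i$,
\[
\lambda_i^2-\lambda_{i+1}^2\lesssim(\log n)^{-1/3}.
\]
Write $\ell=\ell_i$. Choose $x_1$ with $x_1,x_1+\ell_{i+1}e\in D_{i+1}$ such that the vector $v=(h(x_1+\ell_{i+1}e)-h(x_1))/\ell_{i+1}$ has $|v|^2\ge\lambda_{i+1}^2-1/q$. Let $z$ be the center of a block of generation $i$ within distance $\sqrt d\,q\ell$ of $x_1$.

For $|w|\le\ell/2$ and $0\le s<q^2$ put
\[
u_s(w)=\bigl(h(z+w+(s+1)\ell e)-h(z+w+s\ell e)\bigr)/\ell.
\]
All the points involved lie in $D_i$, so $|u_s(w)|\le\lambda_i$. By~\eqref{eq:h}, the mean of $u_s(w)$ over $s$ is within $\lesssim1/q$ of $v$. Expanding the square, the mean of $|u_s(w)-v|^2$ over $s$ is therefore $\lesssim(\log n)^{-1/3}\le K^{-d-6}$.

Let $W$ be an $(\ell/K)$-net of $B(0,\ell/2)$ of size $O(K^d)$. By averaging, there is a multiple $s_0$ of $K^2$, with $s_0+K^2\le q^2$, such that
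\[
\sum_{w\in W}\ \sum_{s_0\le s<s_0+K^2}|u_s(w)-v|^2\lesssim K^{-4}.
\]
The point $x_0=z+s_0\ell e$ is the center of a block. The Cauchy--Schwarz inequality gives~\eqref{eq:periodic} for $x\in x_0+W$, and~\eqref{eq:h} extends it to all of $B(x_0,\ell/2)$.
\end{proof}

\subsection{The contradiction}

Put $y_0=f(x_0)$. By~\eqref{eq:colip} we can choose $t$ with $\ell\lesssim t\le\ell$ such that
\[
U_1\cap f^{-1}(B(y_0,t))\subseteq B(x_0,\ell/4).
\]
Below, $s$ ranges over the integers in $[0,K^2]$. For $y\in B(y_0,t)$, apply~\eqref{eq:periodic} at $x=g_1(y)$. Its first component shows that $y+s\ell v_0$ is within $\lesssim\ell/K$ of $f(x+s\ell e)$, so it lies in $B(y^*,r/2)$. The other components, together with~\eqref{eq:colip}, give
\begin{equation}\label{eq:gj}
|g_j(y+s\ell v_0)-g_j(y)-s\ell v_j|\lesssim\ell/K.
\end{equation}
We also have
\begin{equation}\label{eq:speed}
|s\ell v_1-s\ell e|\lesssim\ell/K\qquad\text{and}\qquad|v_j|\gtrsim1\quad(1\le j\le k).
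\end{equation}
The first estimate follows from~\eqref{eq:periodic}, because $|g_1(f(x))-x|\lesssim\delta$ on $D$. For the second, \eqref{eq:colip} applied to $x_0$ and $x_0+\ell e$ gives $|v_0|\gtrsim1$. Applying $f$ to the two points in~\eqref{eq:gj} with $s=1$ gives $|v_0|\lesssim|v_j|+1/K$.

Let $\varphi_s(y)=(1-|y-y_0-s\ell v_0|/t)_+$, and put $\psi_{j,s}=\mathbf 1_{U_j}\cdot(\varphi_s\circ f)$ and $\psi_j=\psi_{j,0}$.

\begin{claim}\label{claim:shift}
The functions $\psi_j$ and $\psi_{j,s}(\cdot+s\ell v_j)$ are supported in a common ball of radius $\lesssim\ell$, and they differ pointwise by $\lesssim1/K$.
\end{claim}

\begin{proof}
Suppose that one of the two functions is nonzero at $x$. Put $y=f(x)$ if it is the first, and $y=f(x+s\ell v_j)-s\ell v_0$ otherwise. Then $y\in B(y_0,t)$. In both cases, \eqref{eq:colip} and~\eqref{eq:gj} give
\[
|x-g_j(y)|\lesssim\ell/K\qquad\text{and}\qquad|x+s\ell v_j-g_j(y+s\ell v_0)|\lesssim\ell/K.
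\]
Balls of this radius about $g_j(y)$ and $g_j(y+s\ell v_0)$ are mapped into $B$, so they lie in $U_j$. Hence both function values are within $\lesssim1/K$ of $\varphi_0(y)$. Moreover, $|x-g_j(y_0)|\lesssim\ell$.
\end{proof}

The sheets are disjoint and cover $f^{-1}(B)$, so $\varphi_s\circ f=\sum_j\psi_{j,s}$ on $\Omega$. Combining~\eqref{eq:mass}, Claim~\ref{claim:shift} and~\eqref{eq:later}, we obtain
\begin{equation}\label{eq:constant}
\Bigl|\sum_j\int\psi_j(x)\,\rho_i(x+s\ell v_j)\,dx-\int\varphi_0\Bigr|\lesssim\frac{\ell^d}K\qquad\text{for all }s.
\end{equation}
Write $\rho_i=\bar\rho+(1-2^{-d})\mathbf 1_E$, where $E$ is the union of the blocks of generation $i$. Thus $\bar\rho$ equals $2^{-d}$ on the tubes of generation $i$ and equals $\rho_{i+1}$ elsewhere. The sum in~\eqref{eq:constant} is $b(s)+(1-2^{-d})m(s)$, where
\[
b(s)=\sum_j\int\psi_j(x)\,\bar\rho(x+s\ell v_j)\,dx,\qquad m(s)=\sum_j\int\psi_j(x)\,\mathbf 1_E(x+s\ell v_j)\,dx.
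\]

For fixed $x$ and $j$, the points $x+s\ell v_j$ lie on a segment of length $\lesssim K^2\ell$, which is less than $(q-1)\ell$. This segment meets at most one tube of generation $i$ and at most $d+1$ cubes of the grid $\ell_{i+1}\Z^d$. So $\bar\rho$ changes value $O(1)$ times along it, and the total variation of $b$ is $\lesssim\ell^d$. Hence $b$ varies by $\lesssim\ell^d/K$ on one of the intervals $J=[pK,(p+1)K]$ with $0\le p<K$. By~\eqref{eq:constant}, so does $m$.

For $s\in J$, the points $x+s\ell v_j$ lie on a segment of length $\lesssim K\ell$, which meets $\lesssim1$ blocks of generation $i$. By~\eqref{eq:speed}, each block contains $\lesssim1$ of these points. Thus $\sum_{s\in J}m(s)\lesssim\ell^d$. Some $s\in J$ therefore has $m(s)\lesssim\ell^d/K$, and it follows that
\[
m(pK)\lesssim\ell^d/K.
\]

On the other hand, $x_0+pK\ell e$ is the center of a block, and $\psi_1$ is supported in $\bar B(x_0,\ell/4)$. By~\eqref{eq:speed}, translation by $pK\ell v_1$ moves this support into that block. Since $\psi_1\ge\frac12$ on $B(x_0,t/2L)$, we get
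\[
m(pK)\ge\int\psi_1\gtrsim\ell^d.
\]
Together these give $K\lesssim1$, which is false by the choice of $c$. Hence $\beta_d(S)>K^c$, and the proof of Theorem~\ref{thm:lattice} is complete. \qed

\begin{thebibliography}{99}
\setlength{\itemsep}{0in}

\bibitem{Bourgain} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel J. Math.}, 52, 1985.

\bibitem{BK} D.~Burago and B.~Kleiner. Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.}, 8, 1998.

\bibitem{CKR} G.~Calinescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. In \emph{SODA}, 2001.

\bibitem{CNR} A.~Chang, A.~Naor, and K.~Ren. Random zero sets with local growth guarantees. arXiv:2410.21931.

\bibitem{DV} J.~Dunagan and S.~Vempala. On Euclidean embeddings and bandwidth minimization. In \emph{RANDOM-APPROX}, 2001.

\bibitem{Dymond} M.~Dymond. Lipschitz constant $\log n$ almost surely suffices for mapping $n$ grid points onto a cube. arXiv preprint, 2020.

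\bibitem{DKK} M.~Dymond, V.~Kalu\v za, and E.~Kopeck\'a. Mapping $n$ grid points onto a square forces an arbitrarily large Lipschitz constant. \emph{Geom. Funct. Anal.}, 28, 2018.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. In \emph{STOC}, 2003.

\bibitem{Feige} U.~Feige. Approximating the bandwidth via volume respecting embeddings. \emph{J. Comput. System Sci.}, 60, 2000.

\bibitem{HLN} T.~Hyt\"onen, S.~Li, and A.~Naor. Quantitative affine approximation for UMD targets. \emph{Discrete Analysis}, 2016.

\bibitem{KM} Y.-H.~Kim and E.~Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. \emph{Math. Ann.}, 354, 2012.

\bibitem{KLMN} R.~Krauthgamer, J.~R.~Lee, M.~Mendel, and A.~Naor. Measured descent: A new embedding method for finite metrics. \emph{Geom. Funct. Anal.}, 15, 2005. arXiv:cs/0412008.

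\bibitem{KLM} R.~Krauthgamer, N.~Linial, and A.~Magen. Metric embeddings---beyond one-dimensional distortion. \emph{Discrete Comput. Geom.}, 31, 2004.

\bibitem{Lee05} J.~R.~Lee. On distance scales, embeddings, and efficient relaxations of the cut cone. In \emph{SODA}, 2005.

\bibitem{Lee09} J.~R.~Lee. Volume distortion for subsets of Euclidean spaces. \emph{Discrete Comput. Geom.}, 41, 2009.

\bibitem{LiNaor} S.~Li and A.~Naor. Discretization and affine approximation in high dimensions. \emph{Israel J. Math.}, 197, 2013.

\bibitem{Problems} J.~Matou\v sek and A.~Naor, editors. Open problems on embeddings of finite metric spaces. Manuscript, revised 2011.

\bibitem{McMullen} C.~T.~McMullen. Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.}, 8, 1998.

\bibitem{Moser} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.}, 120, 1965.

\bibitem{Rao} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. In \emph{SoCG}, 1999.

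\bibitem{RY} T.~Rivi\`ere and D.~Ye. Resolutions of the prescribed volume form equation. \emph{NoDEA}, 3, 1996.

\bibitem{Vempala} S.~Vempala. Random projection: A new approach to VLSI layout. In \emph{FOCS}, 1998.

\end{thebibliography}

\end{document}
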